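\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,mathtools,bm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\mmse}{\textup{\textsf{MMSE}}}
\newcommand{\hit}{\textup{\textsf{hit}}}
\newcommand{\bS}{\bm{S}}
\newcommand{\bV}{\bm{V}}
\newcommand{\bY}{\bm{Y}}
\newcommand{\bZ}{\bm{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
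\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Friedgut's conjecture via planted inference]
{Friedgut's conjecture on coarse thresholds\\ via planted inference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use a Bayesian inference problem to determine the structure of monotone
properties with coarse thresholds.

Friedgut (1999) proved that a monotone graph property with a coarse threshold
is close to the property of containing one of a list of bounded subgraphs. He
conjectured that symmetry is unnecessary: every monotone Boolean function of
bounded total influence on the $p$-biased cube should be close to a monotone
DNF of bounded width, uniformly in $p$. Weaker structure theorems were
obtained by Bourgain (1999), Hatami (2012), and Keevash, Lifshitz, Long and
Minzer (2024).

In this paper we prove the conjecture with optimal bounds. Total influence $K$
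and error $\epsilon$ allow width $\exp(O(K/\epsilon))$, and the result holds
with relative error for properties of arbitrarily small measure. At the price
of a larger width, the DNF can be made invariant under all symmetries of the
function. We also show, with no hypothesis on influences, that every monotone
property has nearly the same hitting time as some DNF of bounded width. The
proofs take place in the planted model of Mossel, Niles-Weed, Sohn, Sun and
Zadik (2023), in which one observes the union of a signal with independent
noise.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider a monotone property of a random subset $x\subseteq[n]$ which
contains each element independently with probability $p$. Write $f$ for the
indicator of the property and $\mu_p(f)$ for its probability. The speed of the
transition from zero to one is measured by
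$I_p(f)=p\,\frac{d}{dp}\mu_p(f)$, and the threshold is \emph{coarse} if this
quantity stays bounded somewhere in the critical window. This paper is about
the structure forced by a bound on $I_p(f)$.

The standard example of a coarse threshold is the appearance of a triangle in
$G(n,p)$. More generally, $I_p(f)\le w$ whenever all minimal sets with the
property have at most $w$ elements; such a function is called a \emph{monotone
DNF of width at most $w$}. Friedgut \cite{Fri99} proved an approximate
converse for graph properties, and this is now a basic tool for establishing
sharp thresholds. His proof depends on invariance under relabelling the
vertices. He conjectured \cite[Conjecture~1.5]{Fri99} (see also
\cite[\S10.5]{OD14}) that the following question has a positive answer with no
symmetry assumption:
\begin{quotation}\centering
\emph{If $f$ is monotone and $I_p(f)\le K$, is $f$ within $\epsilon$ of a
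monotone DNF\\ whose width depends only on $K$ and $\epsilon$?}
\end{quotation}
For $p$ bounded away from zero and one, this follows from Friedgut's junta
theorem \cite{Fri98}. The difficulty is to obtain a bound that is uniform as
$p\to0$, where, as the triangle shows, $f$ need not be close to a function of
few coordinates.

Our approach comes from statistical inference. Mossel, Niles-Weed, Sohn, Sun
and Zadik \cite{MNSSZ} studied the recovery of a hidden set $\bS$ from its
union $\bY=\bS\cup\bV$ with independent noise. They showed that, for large
classes of planted subgraphs, the behavior of the posterior is governed by
expectation thresholds of the noise, and they viewed the resulting
``all-or-nothing'' transition as an inference analogue of a sharp threshold.
We run this connection in the other direction, and use the posterior to prove
theorems about thresholds.

\subsection{An overview}
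We answer Friedgut's question affirmatively, and determine the tradeoff
between width and error.

\begin{theorem}[Main result, informally stated]
Every monotone function $f$ is within $O(I_p(f)/\log w)$ of a monotone DNF of
width at most $w$. This is best possible up to the implied constant.
\end{theorem}

\noindent The formal statement is Theorem~\ref{t:main}. We give two extensions
that are not part of the conjecture. Theorem~\ref{t:symmetric} provides a DNF
with all the symmetries of $f$, which extends Friedgut's theorem on graph
properties to every permutation group. Theorem~\ref{t:hitting} concerns
arbitrary monotone properties, sharp or coarse: when elements arrive at random
times, there is a DNF of bounded width which becomes true at nearly the same
time as $f$.

\subsection{Earlier work and further motivations}
The paper draws on two lines of research.
\begin{enumerate}[1.]
\item \textbf{The structure of coarse thresholds.}
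In an appendix to \cite{Fri99}, Bourgain showed that a balanced monotone
function of bounded influence has a \emph{booster}, a bounded set whose
presence noticeably raises the probability of the property. Hatami
\cite{Hat12} proved that any Boolean function with $I_p(f)\le K$ is within
$\epsilon$ of a \emph{pseudo-junta}, of complexity exponential in a polynomial
of $K/\epsilon$, and deduced the existence of boosters that raise the
probability to $1-\epsilon$. His approximating function need not be monotone.
Keevash, Lifshitz, Long and Minzer \cite{KLLM} used global hypercontractivity
to prove a quantitatively sharp form of Bourgain's theorem, valid also for
properties of small measure. They asked in \cite{KLLM21} for a version of
Hatami's theorem in that regime. These results find sets that make the
property likely, but do not show that the union of the corresponding events
approximates it. To our knowledge they are the closest previous results, and
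we know of no earlier proof of the conjecture. See \cite{Per24} for a survey
of sharp thresholds.

Recent advances concern the location of thresholds
\cite{FKNP,PP24,OAI-KK} and the width of the critical window for graph
properties \cite{OAI-FK}. We do not use them here.

\item \textbf{Inference in planted models.}
We borrow the Bernoulli inference model of \cite[\S3]{MNSSZ}, together with
two of its ideas. The first is the Nishimori identity, by which the signal can
be exchanged for a sample from the posterior. The second is that a spread
signal cannot be recovered, so that successful recovery must be explained by a
failure of spread. In \cite{MNSSZ} the prior is uniform on a structured
family, and one estimates the signal itself. Here the prior is a product
measure, and we estimate functions of the signal. The related device of
restricting a $p$-biased function to a random set of density about $2p$ was
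used by Dinur, Filmus and Harsha \cite{DFH} for functions of low degree.
\end{enumerate}
From a \textbf{technical standpoint}, we also use Friedgut's proof of the
junta theorem \cite{Fri98}, an inequality from \cite{KLLM}, and the sorting
operators from monotonicity testing \cite{GGLRS}. The main new point is that
sorting the \emph{posterior} cube makes a function exactly monotone without
destroying its locality.

\section{Main results}

This section is organized as follows:
\begin{itemize}
\item In \S\ref{ss:defs} we define influence, width and sketches.
\item In \S\ref{ss:statement} we state the main theorem and show that it is
optimal.
\item In \S\ref{ss:beyond} we state the results that go beyond the conjecture.
\item In \S\ref{ss:intuition} we outline the proofs.
\end{itemize}

\subsection{Influence, width and sketches}\label{ss:defs}
We identify $\{0,1\}^n$ with the subsets of $[n]$, and write $x+e$ and $x-e$
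for $x\cup\{e\}$ and $x\setminus\{e\}$. The $p$-biased product measure is
$\mu_p$. Boolean functions take values in $\{0,1\}$, and \emph{monotone} means
nondecreasing under inclusion. The letter $C$ denotes an absolute constant,
whose value may change from one occurrence to the next.

\begin{definition}[total influence]
Let $\Delta_ef(x)=f(x+e)-f(x-e)$. The \emph{total influence} of a Boolean
function $f$ is
\[
I_p(f)=p\sum_{e\in[n]}\mu_p(\Delta_ef\ne0).
\]
\end{definition}

For monotone $f$ this equals $p\,\frac{d}{dp}\mu_p(f)$, by the Margulis--Russo
formula. For every Boolean $f$, the Poincar\'e inequality gives
$\Var_{\mu_p}f\le I_p(f)$.

A \emph{monotone DNF of width at most $w$} is the indicator that $x$ contains
some member of a given family of sets, its \emph{terms}, each of size at most
$w$. The two constant functions are included.

\begin{definition}[sketch]
For a family $\cG$ of subsets of $[n]$, let
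\[
\|\cG\|_p=\sum_{G\in\cG}p^{|G|},\qquad
J_{\cG}(x)=\bigcup\{G\in\cG:G\subseteq x\}.
\]
We call $J_{\cG}(x)$ the \emph{sketch} of $x$. The family is
\emph{$k$-bounded} if its members have size at most $k$.
\end{definition}

For example, if $\cG$ is the family of triangles, then the sketch of a graph
is the union of its triangles. If $\cG$ is $k$-bounded and $c\ge1$, then
\begin{equation}\label{e:basic}
\E_{\mu_p}|J_{\cG}(x)|\le k\|\cG\|_p,\qquad
\|\cG\|_{cp}\le c^k\|\cG\|_p.
\end{equation}

\subsection{Statement of the approximation theorem}\label{ss:statement}

\begin{theorem}[Friedgut's conjecture, with optimal width]\label{t:main}
Let $0<p\le1/2$, and let $f$ be a monotone Boolean function. For every $w\ge2$
there is a monotone DNF $D$ of width at most $w$ such that
\[
\mu_p(f\ne D)\le\frac{C\,I_p(f)}{\log w}.
\]
In particular, if $I_p(f)\le K$ with $K\ge1$, then for every $0<\epsilon<1$
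error at most $\epsilon$ is achieved with width at most $\exp(CK/\epsilon)$.
\end{theorem}

The familiar dual tribes function shows that the bound cannot be improved, for
any value of $p$.

\begin{example}[the width is optimal]\label{x:tribes}
Fix $p\le1/2$, an integer $w\ge1$, and $0<\delta\le1/2$. Take $m=2w$ disjoint
blocks of a common size $b$, chosen so that $a=(1-p)^b$ lies in
$[\delta/(2m),\delta/m]$. Let $f(x)=1$ if $x$ meets every block. Then
\[
I_p(f)\le pmb(1-p)^{b-1}\le2ma\log(1/a)\le2\delta\log(4w/\delta).
\]
Let $E_i$ be the event that $x$ misses exactly $i$ blocks, so that
$\mu_p(E_0)\ge1/2$ and $\mu_p(E_1)\ge\delta/4$. Emptying a uniformly random
block turns $\mu_p(\cdot\,|\,E_0)$ into $\mu_p(\cdot\,|\,E_1)$, and leaves a
given term of size at most $w$ intact with probability at least $1/2$. So if
$D$ has width at most $w$ and $t=\mu_p(D=1\,|\,E_0)$, then
\[
\mu_p(f\ne D)\ge\frac{1-t}{2}+\frac t2\cdot\frac\delta4\ge\frac\delta8.
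\]
Taking $\delta=10\epsilon$ and
$w=\lfloor(\delta/4)\exp(K/(2\delta))\rfloor$ shows that width
$\exp(\Omega(K/\epsilon))$ is necessary, for all $K\ge1$ and all sufficiently
small $\epsilon$.
\end{example}

Since the error in Theorem~\ref{t:main} is linear in $I_p(f)$, the theorem
remains informative when $\mu_p(f)$ tends to zero. This gives the following
version of Hatami's booster theorem for properties of small measure.

\begin{corollary}[properties of small measure]\label{c:sparse}
Let $0<p\le1/2$, $K\ge1$ and $0<\epsilon<1$. Suppose $f\not\equiv0$ is
monotone and $I_p(f)\le K\mu_p(f)$. Then there is a monotone DNF $D$ of width
at most $\exp(CK/\epsilon)$ with $\mu_p(f\ne D)\le\epsilon\mu_p(f)$, and some
term $T$ of $D$ satisfies $\mu_p(f=1\,|\,T\subseteq x)\ge1-\epsilon$.
\end{corollary}

\subsection{Results beyond the conjecture}\label{ss:beyond}
We deduce Theorem~\ref{t:main} from a structure theorem for all Boolean
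functions. Its first part improves the complexity in Hatami's theorem for the
$p$-biased cube to $\exp(O(K/\epsilon))$.

\begin{theorem}[approximation by a function of a sketch]\label{t:sketch}
Let $0<p\le1/2$, let $f$ be Boolean, and let $d\ge1$ be an integer. There are
a $Cd$-bounded family $\cG$ and a Boolean function $h$ such that
\[
\|\cG\|_p\le\exp(Cd)\,I_p(f),\qquad
\mu_p(f\ne h\circ J_{\cG})\le\frac{I_p(f)}{d}.
\]
If $f$ is monotone, then $h$ can be taken to be monotone.
\end{theorem}

The construction is random and does not respect the symmetries of $f$. The
next result restores them.

\begin{theorem}[symmetric approximation]\label{t:symmetric}
Let $0<p\le1/2$, $K\ge1$ and $0<\epsilon<1$. Let $f$ be a monotone Boolean
function with $I_p(f)\le K$, invariant under a group $\Gamma$ of permutations
of $[n]$. Then there is a $\Gamma$-invariant monotone DNF $D$ of width at most
$\exp\exp(CK/\epsilon)$ with $\mu_p(f\ne D)\le\epsilon$.
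\end{theorem}

Our last result treats all values of $p$ at once. Let $(U_e)_{e\in[n]}$ be
independent and uniform on $[0,1]$, and put $x_t=\{e:U_e\le t\}$. The
\emph{hitting time} $\hit(f)$ of a monotone Boolean function is the least $t$
with $f(x_t)=1$; we set $\hit(f)=1$ if $f\equiv0$.

\begin{theorem}[hitting times are local]\label{t:hitting}
For every $0<\epsilon<1$ there is $w=w(\epsilon)$ with the following property.
For every $n$ and every nonconstant monotone Boolean function $f$ on
$\{0,1\}^n$, there is a monotone DNF $D$ of width at most $w$ such that
\[
\P\bigg(\frac1{1+\epsilon}\le\frac{\hit(D)}{\hit(f)}\le1+\epsilon\bigg)
\ge1-\epsilon.
\]
\end{theorem}

\begin{example}[symmetry and hitting times cannot be combined]
Majority is invariant under all permutations, and its hitting time is close to
$1/2$. A monotone DNF of width at most $w$ with the same symmetries is either
identically zero or of the form $\Ind{|x|\ge j}$ with $j\le w$. Its hitting
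time is therefore either $1$, or $O(w/n)$ in expectation. So the DNF in
Theorem~\ref{t:hitting} cannot in general be invariant.
\end{example}

\subsection{Intuition from inference and proof outline}\label{ss:intuition}
Regard the input of $f$ as a signal $\bS\sim\mu_p$, and hide it in independent
noise $\bV$ of the same density. However small $p$ is, the posterior law of
$\bS$ given $\bY=\bS\cup\bV$ is a nearly unbiased product measure on the
subsets of $\bY$. On this cube the junta theorem applies, so $f(\bS)$ is
almost determined by the coordinates of large posterior influence.

A coordinate $e$ has large posterior influence when one can infer from $\bY$
that $e$ has a fair chance of being pivotal for $\bS$. We show that such an
inference is almost always explained by a small set contained in $\bY$. Hence
the relevant coordinates lie in a sketch $J_{\cG}(\bY)$. Outside the sketch we
may exchange signal and noise, and this rarely changes $f$. Fixing the noise
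leaves a function of a sketch of the signal. This is done in
Section~\ref{s:bernoulli}.

The resulting function need not be monotone, since enlarging the signal can
enlarge the sketch and so discard part of the noise. Taking its up-closure
could create a large error. In Section~\ref{s:dnf} we instead sort its values
along each direction of a posterior cube. Sorting produces a monotone
function, does not increase the distance to $f$, and leaves irrelevant
coordinates irrelevant. These three facts give Theorem~\ref{t:main}. In
Section~\ref{s:symmetric} we exchange signal and noise once more, using a
regularized sketch, to prove Theorems~\ref{t:symmetric} and~\ref{t:hitting}.

\section{Estimation in the Bernoulli model: definitions and key bounds}
\label{s:bernoulli}

No monotonicity is assumed in this section.
\begin{itemize}
\item In \S\ref{ss:model} we define the model and the exchange of signal and
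noise.
\item In \S\ref{ss:nothing} we show that an event can be inferred from $\bY$
only for a local reason.
\item In \S\ref{ss:mmse} we construct a sketch from which $f(\bS)$ can be
estimated.
\end{itemize}

We use the Fourier expansion $F=\sum_T\hat F(T)\chi_T$ under a biased measure
$\mu_r$, where $\chi_T(x)=\prod_{e\in T}(x_e-r)/\sqrt{r(1-r)}$. We write
$F^{\le k}$ for the part with $|T|\le k$. We need the following standard
hypercontractive inequalities \cite[Chapters 9 and 10]{OD14}: if $F$ has
degree at most $k$, then
\begin{equation}\label{e:bonami}
\|F\|_4\le3^{k/2}\|F\|_2\ \text{ for }r=\tfrac12,\qquad
\|F\|_4\le3^{k}\|F\|_2\ \text{ for }\tfrac13\le r\le\tfrac23.
\end{equation}

\subsection{The Bernoulli inference model}\label{ss:model}

\begin{definition}[Bernoulli model with product prior]\label{d:model}
Let $0<p\le1/2$. The signal $\bS$ and the noise $\bV$ are independent samples
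from $\mu_p$, and the observation is $\bY=\bS\cup\bV$. For a Boolean function
$f$ and a family $\cG$, define
\[
\mmse_p(f,\cG)=\E\,\Var\Big(f(\bS)\,\Big|\,\bY,\ \bS\cap J_{\cG}(\bY)\Big).
\]
This is the minimum mean squared error in estimating $f(\bS)$ when the signal
is revealed on the sketch of the observation.
\end{definition}

The law of $\bY$ is $\mu_q$, where $q=2p-p^2\le3/4$. Given $\bY=Y$, the signal
is an $r$-biased random subset of $Y$, where $r=p/q\in[1/2,2/3]$. Let $f_Y$ be
the restriction of $f$ to subsets of $Y$, expanded under $\mu_r$. Then
\begin{equation}\label{e:mmse.fourier}
\mmse_p(f,\cG)=\E\sum_{T\subseteq\bY,\ T\not\subseteq J_{\cG}(\bY)}
\hat f_{\bY}(T)^2.
\end{equation}
The next lemma is our form of the Nishimori identity.

\begin{lemma}[exchange of signal and noise]\label{l:swap}
Let $\bS^*=(\bS\cap J_{\cG}(\bY))\cup(\bV\setminus J_{\cG}(\bY))$. Then
\[
\P(f(\bS)\ne f(\bS^*))\le4\,\mmse_p(f,\cG).
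\]
\end{lemma}

\begin{proof}
Given $\bY$, the pairs $(\bS_e,\bV_e)$ are independent, and each is
exchangeable. Hence $(\bY,\bS^*)$ has the same law as $(\bY,\bS)$. Let $m$ be
the conditional mean of $f(\bS)$ given $\bY$ and $\bS\cap J_{\cG}(\bY)$. The
estimator $\Ind{m\ge1/2}$ differs from $f(\bS)$ with probability
$\E\min(m,1-m)\le2\,\mmse_p(f,\cG)$. Since $\bS$ and $\bS^*$ agree on
$J_{\cG}(\bY)$, the same estimator differs from $f(\bS^*)$ with the same
probability.
\end{proof}

For fixed noise, the revealed part of the signal is itself a sketch.

\begin{lemma}[fixing the noise]\label{l:fix}
Let $\cG$ be $k$-bounded, and for $v\subseteq[n]$ let
$\cG/v=\{(G\setminus v)+e:e\in G\in\cG\}$. Then $\cG/v$ is $k$-bounded,
\[
J_{\cG/v}(x)=x\cap J_{\cG}(x\cup v)\ \text{ for all }x,
\qquad\text{and}\qquad
\E\|\cG/\bV\|_p\le k2^k\|\cG\|_p.
\]
\end{lemma}

\begin{proof}
The inclusion $(G\setminus v)+e\subseteq x$ holds exactly when $e\in x$ and
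$G\subseteq x\cup v$, which gives the identity. Each $G$ contributes at most
$k$ sets, all containing $G\setminus v$, and
$\E p^{|G\setminus\bV|}\le(2p)^{|G|}$.
\end{proof}

\subsection{``Nothing'' can be inferred without a local reason}
\label{ss:nothing}
The following inequality and its replacement proof are due to Keevash,
Lifshitz, Long and Minzer \cite{KLLM}. We include the argument in order to
cover the range $q\le3/4$.

\begin{lemma}[low-degree weight of sets without boosters]\label{l:level}
Let $0<q\le3/4$, and let $\cB$ be a family with
$\mu_q(\cB\,|\,L\subseteq x)\le\beta$ for all $|L|\le k$. Then
\[
\|\mathbf1_{\cB}^{\le k}\|_2^2\le(72^k\beta)^{1/4}\mu_q(\cB).
\]
\end{lemma}

\begin{proof}
Put $F=\mathbf1_{\cB}^{\le k}$ and $\sigma^2=q(1-q)$. The character $\chi$ of
a single coordinate satisfies $|\E\chi^3|\le\sigma^{-1}$ and
$\E\chi^4\le\sigma^{-2}$. So for real $a,b$ and a uniform sign $\xi$,
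\[
\E(a+\chi b)^4\le a^4+8a^2b^2+3\sigma^{-2}b^4
\le\E(a+\sqrt2\,\xi b)^4+3\sigma^{-2}b^4.
\]
Apply this to each coordinate in turn, with independent signs $\xi_e$, and
then use \eqref{e:bonami}. With $W_L=\sum_{T\supseteq L}\hat F(T)^2$, we get
\begin{align*}
\E F^4
&\le\sum_{|L|\le k}(3\sigma^{-2})^{|L|}\,
\E\bigg(\sum_{T\supseteq L}\hat F(T)\prod_{e\in T\setminus L}\sqrt2\,\xi_e
\bigg)^4\\
&\le\sum_{|L|\le k}(3\sigma^{-2})^{|L|}\,36^{k-|L|}\,W_L^2.
\end{align*}
Let $\Delta_L=\prod_{e\in L}\Delta_e$. By Parseval, Cauchy--Schwarz, and
$1-q\ge1/4$,
\begin{align*}
\sigma^{-2|L|}W_L\le\E(\Delta_L\mathbf1_{\cB})^2
&\le2^{|L|}\sum_{L'\subseteq L}\mu_q(\cB\,|\,x\cap L=L')\\
&\le2^{|L|}\sum_{L'\subseteq L}4^{|L\setminus L'|}\beta=10^{|L|}\beta.
\end{align*}
Therefore $\E F^4\le36^k\beta\sum_LW_L\le72^k\beta\mu_q(\cB)$. The lemma
follows from H\"older's inequality,
$\|F\|_2^2=\langle F,\mathbf1_{\cB}\rangle\le\|F\|_4\,\mu_q(\cB)^{3/4}$.
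\end{proof}

The next lemma plays the role of the ``nothing'' theorem for spread priors in
\cite[\S3.5]{MNSSZ}. Both of its bounds are proportional to the prior
probability $\pi$, which will let us sum them over all $n$ coordinates.

\begin{lemma}[local explanation of the posterior]\label{l:local}
In the model of Definition~\ref{d:model}, let $\cA$ be any family, let
$\pi=\mu_p(\cA)$, and let $0<\theta\le1/2$. There is a
$C\log(1/\theta)$-bounded family $\cL$, possibly containing the empty set,
such that $\|\cL\|_q\le\theta^{-C}\pi$ and
\[
\P\Big(\P(\bS\in\cA\,|\,\bY)\ge\theta
\text{ and $\bY$ contains no member of $\cL$}\Big)\le\theta\pi.
\]
\end{lemma}

\begin{proof}
We build $\cL$ greedily, starting with no members. At each stage let $\cB$ be
the set of values of $\bY$ in the displayed event, and let $b=\mu_q(\cB)$.
Initially $b\le\pi/\theta$, by Markov's inequality. We stop once
$b\le\theta\pi$.

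Suppose $b>\theta\pi$, and let $k=\lceil\log_2(2/\theta^3)\rceil$. The
correlation $\rho$ of $\bS_e$ and $\bY_e$ satisfies
$\rho^2=(1-p)/(2-p)\le1/2$. Expanding $\mathbf1_{\cA}$ under $\mu_p$ and
$\mathbf1_{\cB}$ under $\mu_q$ gives
\[
\theta b\le\P(\bS\in\cA,\bY\in\cB)
=\sum_T\rho^{|T|}\,\widehat{\mathbf1_{\cA}}(T)\,\widehat{\mathbf1_{\cB}}(T)
\le\pi^{1/2}\Big(\|\mathbf1_{\cB}^{\le k}\|_2^2+2^{-k}b\Big)^{1/2}.
\]
Since $\theta^2b^2/\pi>\theta^3b$, it follows that
$\|\mathbf1_{\cB}^{\le k}\|_2^2\ge\theta^3b/2$. By Lemma~\ref{l:level}, some
set $L$ with $|L|\le k$ has
\[
\mu_q(\cB\,|\,L\subseteq x)\ge72^{-k}(\theta^3/2)^4\ge\theta^C.
\]
Add $L$ to $\cL$. This raises $\|\cL\|_q$ by $q^{|L|}$, and lowers $b$ by at
least $\theta^Cq^{|L|}$. No set is added twice, so the procedure terminates,
and it does so with $\|\cL\|_q\le\theta^{-C-1}\pi$.
\end{proof}

\subsection{A sketch with small MMSE}\label{ss:mmse}

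\begin{proposition}[MMSE upper bound]\label{p:mmse}
Let $0<p\le1/2$, let $f$ be Boolean, and let $d\ge1$ be an integer. There is a
$Cd$-bounded family $\cG$ such that
\[
\|\cG\|_p\le\exp(Cd)\,I_p(f),\qquad\mmse_p(f,\cG)\le I_p(f)/d.
\]
\end{proposition}

\begin{proof}
Write $I=I_p(f)$, $\pi_e=\mu_p(\Delta_ef\ne0)$, and
$a_e=\P(\Delta_ef(\bS)\ne0\,|\,\bY)$. The variable $a_e$ has mean $\pi_e$ and
depends only on $\bY-e$. Note that $q\sum_e\pi_e\le2I$.

Let $\theta=10^{-4d}$. For each $e$, apply Lemma~\ref{l:local} on the ground
set $[n]-e$ to the event $\{\Delta_ef\ne0\}$, obtaining a family $\cL_e$. Put
\[
\cG=\{L+e:e\in[n],\ L\in\cL_e\}.
\]
This family is $Cd$-bounded, and $\|\cG\|_p\le\theta^{-C}I$. If
$e\in\bY\setminus J_{\cG}(\bY)$, then $\bY-e$ contains no member of $\cL_e$.
Separating the cases $a_e<\theta$ and $a_e\ge\theta$, we obtain
\begin{equation}\label{e:outside}
\E\sum_{e\in\bY\setminus J_{\cG}(\bY)}a_e^{3/2}
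\le q\sum_e(\theta^{1/2}+\theta)\pi_e\le4\theta^{1/2}I.
\end{equation}

We now follow the proof of the junta theorem \cite{Fri98}, on the posterior
cube. For $e\in\bY$, the function $\phi=\Delta_ef_{\bY}$ takes values in
$\{0,\pm1\}$, and is nonzero with $\mu_r$-probability $a_e$. By
\eqref{e:bonami},
\[
\|\phi^{\le d}\|_2^2\le\|\phi^{\le d}\|_4\|\phi\|_{4/3}
\le3^d\|\phi^{\le d}\|_2\,a_e^{3/4}.
\]
Hence
\[
\sum_{T\ni e,\ |T|\le d}\hat f_{\bY}(T)^2\le9^da_e^{3/2},
\qquad\text{while}\qquad
\sum_T|T|\,\hat f_{\bY}(T)^2=r(1-r)\sum_{e\in\bY}a_e.
\]
Split \eqref{e:mmse.fourier} into the sets with $|T|>d$ and those with
$|T|\le d$. Using \eqref{e:outside}, we conclude that
\[
\mmse_p(f,\cG)\le\frac{I}{2d}+4\cdot9^d\theta^{1/2}I\le\frac Id.\qedhere
\]
\end{proof}

\section{Approximation of monotone functions by narrow DNFs}\label{s:dnf}

In this section we prove Friedgut's conjecture.
\begin{itemize}
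\item In \S\ref{ss:sorting} we define the sorting operator and establish its
properties.
\item In \S\ref{ss:main.proofs} we prove Theorems~\ref{t:sketch}
and~\ref{t:main}, and Corollary~\ref{c:sparse}.
\end{itemize}

\subsection{Sorting the posterior cube}\label{ss:sorting}
For $v\subseteq[n]$ and $e\in[n]$, define an operator on Boolean functions by
\[
(M_e^vg)(x)=
\begin{cases}
\max\{g(x-e),g(x+e)\}&\text{if }e\in x\setminus v,\\
\min\{g(x-e),g(x+e)\}&\text{if }e\in v\setminus x,\\
g(x)&\text{otherwise.}
\end{cases}
\]
Let $M^v=M_n^v\cdots M_1^v$. Given $\bS\cup\bV$ and $\bS\cap\bV$, the signal
is uniform on the cube between these two sets. The value $(M^{\bV}g)(\bS)$ is
obtained by sorting $g$ along each direction of that cube, as in \cite{GGLRS},
and then evaluating at $\bS$.

\begin{lemma}[sorting]\label{l:sort}
Let $g$ be a Boolean function.
\begin{enumerate}[(a)]
\item For every $v$, the function $M^vg$ is monotone.
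\item If $f$ is a monotone Boolean function and $\bV\sim\mu_p$, then
\[
\E\,\mu_p(M^{\bV}g\ne f)\le\mu_p(g\ne f).
\]
\item If $g(x)$ is a function of $J_{\cG}(x)$, then
$(M^vg)(x)=(M^vg)(J_{\cG/v}(x))$ for all $x$ and $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $e$ and all coordinates other than $e$, and write $g_0=g(x-e)$ and
$g_1=g(x+e)$. The operator $M_e^v$ replaces the pair $(g_0,g_1)$ by
$(g_0,g_0\vee g_1)$ if $e\notin v$, and by $(g_0\wedge g_1,g_1)$ if $e\in v$.

(a) In both cases the new pair is nondecreasing, so $M_e^vg$ is monotone in
direction $e$. Each entry of the new pair is a nondecreasing function of
$(g_0,g_1)$, so $M_e^v$ preserves monotonicity in every other direction. Thus
$M^vg$ is monotone in all directions.

(b) Define $f_0\le f_1$ in the same way. Sorting two pairs of numbers does not
increase their $\ell^1$ distance, so
\[
|(g_0\wedge g_1)-f_0|+|(g_0\vee g_1)-f_1|\le|g_0-f_0|+|g_1-f_1|.
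\]
Averaged over $x_e$ and $\bV_e$, the error after applying $M_e^{\bV}$ equals
\begin{align*}
&(1-p)^2|g_0-f_0|+p^2|g_1-f_1|
+p(1-p)\Big(|(g_0\wedge g_1)-f_0|+|(g_0\vee g_1)-f_1|\Big)\\
&\qquad\le(1-p)|g_0-f_0|+p|g_1-f_1|.
\end{align*}
Hence $\E\,\mu_p(M_e^{\bV}g\ne f)\le\mu_p(g\ne f)$. The function
$M_{e-1}^{\bV}\cdots M_1^{\bV}g$ is independent of $\bV_e$, so we may apply
this inequality for $e=1,\ldots,n$ in turn.

(c) Fix $x$ and $v$, and let $u=x\cup v$ and $A=J_{\cG}(u)$. Call a function
\emph{$A$-local} if its value at $z$ depends only on $z\cap A$ as $z$ ranges
over the subsets of $u$. The function $g$ is $A$-local, since
$J_{\cG}(z)=J_{\cG}(z\cap A)$ for $z\subseteq u$. Each $M_e^v$ preserves this
property. Indeed, if $e\notin u$, then it changes no value on subsets of $u$.
If $e\in u\setminus A$, then $g_0=g_1$ on subsets of $u$, and again nothing
changes there. If $e\in A$, then the new value at $z\subseteq u$ is determined
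by $z_e$, $g(z-e)$ and $g(z+e)$, all of which are determined by $z\cap A$.
Therefore $(M^vg)(x)=(M^vg)(x\cap A)$, and $x\cap A=J_{\cG/v}(x)$ by
Lemma~\ref{l:fix}.
\end{proof}

\subsection{Proofs of the approximation theorems}\label{ss:main.proofs}

\begin{proof}[Proof of Theorem~\ref{t:sketch}]
We may assume that $I=I_p(f)>0$. Take $\cG$ from Proposition~\ref{p:mmse},
applied with $36d$ in place of $d$, and abbreviate $J=J_{\cG}$. For
$v\subseteq[n]$ let
\[
g_v(x)=f\Big(\big(x\cap J(x\cup v)\big)\cup\big(v\setminus J(x\cup v)\big)\Big).
\]
Let $x'=J_{\cG/v}(x)=x\cap J(x\cup v)$. Then
$J(x\cup v)\subseteq x'\cup v\subseteq x\cup v$, so
$J(x'\cup v)=J(x\cup v)$. It follows that $g_v=g_v\circ J_{\cG/v}$. By
Lemmas~\ref{l:swap} and~\ref{l:fix},
\[
\E\,\mu_p(g_{\bV}\ne f)\le\frac{I}{9d},\qquad
\E\|\cG/\bV\|_p\le\exp(Cd)\,I.
\]
By Markov's inequality, for some $v$ both quantities are at most three times
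their means. Put $g=g_v$ and $\cG'=\cG/v$. Then $g=g\circ J_{\cG'}$ and
$\mu_p(g\ne f)\le I/(3d)$, which proves the first assertion.

Now suppose that $f$ is monotone. By Lemma~\ref{l:sort}(b), Lemma~\ref{l:fix}
and Markov's inequality, there is a set $v'$ such that $h=M^{v'}g$ and
$\cG''=\cG'/v'$ satisfy
\[
\mu_p(h\ne f)\le\frac Id,\qquad\|\cG''\|_p\le\exp(Cd)\,I.
\]
The family $\cG''$ is $Cd$-bounded. By parts (a) and (c) of
Lemma~\ref{l:sort}, the function $h$ is monotone and $h=h\circ J_{\cG''}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Write $I=I_p(f)$. One of the two constant functions has error at most
$2\Var_{\mu_p}f\le2I$, so we may assume that $w$ exceeds a large absolute
constant. Take $\cG$ and a monotone $h$ from Theorem~\ref{t:sketch}. Let $D$
be the DNF whose terms are the sets $T$ with $|T|\le w$ and
$h(J_{\cG}(T))=1$.

Since $h\circ J_{\cG}$ is monotone, $D\le h\circ J_{\cG}$. Conversely, if
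$h(J_{\cG}(x))=1$ and $|J_{\cG}(x)|\le w$, then $J_{\cG}(x)$ is a term,
because $J_{\cG}\circ J_{\cG}=J_{\cG}$; and so $D(x)=1$. By \eqref{e:basic},
\[
\mu_p(f\ne D)\le\frac Id+\mu_p\big(|J_{\cG}(x)|>w\big)
\le\frac Id+\frac{\exp(Cd)\,I}{w}.
\]
Taking $d=\lfloor(\log w)/(2C)\rfloor$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sparse}]
Theorem~\ref{t:main} gives a DNF $D$ of the stated width with
$\mu_p(f\ne D)\le\epsilon\mu_p(f)/2$. Then $\mu_p(D)\ge\mu_p(f)/2$, so
$\mu_p(f=0\,|\,D=1)\le\epsilon$. Order the terms, and partition the event
$\{D=1\}$ according to the first term contained in $x$. For some term $T$,
\[
\mu_p\big(f=0\,\big|\,T\subseteq x,
\text{ and $x$ contains no earlier term}\big)\le\epsilon.
\]
Given $T\subseteq x$, the law of $x$ is a product measure. The events
$\{f=0\}$ and ``$x$ contains no earlier term'' are both decreasing, so
Harris's inequality gives $\mu_p(f=0\,|\,T\subseteq x)\le\epsilon$.
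\end{proof}

\section{Symmetric approximations and hitting times}\label{s:symmetric}

The DNF constructed above depends on the chosen noise, and is accurate only at
one density. The following proposition addresses both limitations.

\begin{proposition}[compatible approximations]\label{p:compatible}
Let $f$ be a monotone Boolean function invariant under a permutation group
$\Gamma$. Let $0<p_1\le\dots\le p_k\le1/2$ with $p_k\le\Lambda p_1$, and
suppose $I_{p_i}(f)\le K$ for all $i$, where $K\ge1$. For $0<\epsilon<1$ there
are $\Gamma$-invariant monotone DNFs $D_1,\ldots,D_k$, of width bounded in
terms of $k,\Lambda,K,\epsilon$ only, such that
\begin{equation}\label{e:compatible}
\mu_{p_i}(f>D_i)\le\epsilon\quad\text{and}\quad
\mu_{p_j}(D_i>f)\le\epsilon\qquad\text{for all }i\le j.
\end{equation}
If $k=\Lambda=1$, the width is at most $\exp\exp(CK/\epsilon)$.
\end{proposition}

Theorem~\ref{t:symmetric} is the case $k=\Lambda=1$. The rest of the section
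is organized as follows:
\begin{itemize}
\item In \S\ref{ss:regular} we prove Proposition~\ref{p:compatible}.
\item In \S\ref{ss:hitting} we deduce Theorem~\ref{t:hitting}.
\end{itemize}

\subsection{Exchange outside a regular sketch}\label{ss:regular}
The plan is to find an invariant sketch with a consistency property: for each
small set $H\subseteq\bY$ that is relevant to $f$, the part of $H$ lying in
the sketch of $\bY$ is determined by $H$ alone. The exchange of signal and
noise is then monotone in the signal. We obtain consistency by pigeonholing
over a rapidly decreasing sequence of scales, as in the strong regularity
lemma of \cite{AFKS}.

\begin{proof}[Proof of Proposition~\ref{p:compatible}]
Let $\delta=\epsilon/39$ and $s=2p_k$. In the Bernoulli model at any of the
densities $p_j$, a given set $A$ lies in $\bY$ with probability at most
$s^{|A|}$.

\smallskip\noindent\emph{Step 1: symmetrized weights.}
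Apply Proposition~\ref{p:mmse} at each $p_j$, and let $\cG$ be the union of
the resulting families. Enlarging a family cannot increase the MMSE. So by
\eqref{e:basic} we can arrange that $\cG$ is $d$-bounded and
\[
2^d\|\cG\|_s\le B,\qquad\mmse_{p_j}(f,\cG)\le\delta\ \text{ for all }j,
\]
where $d$ and $B\ge1$ depend only on $k,\Lambda,K,\epsilon$. The same holds
for each translate $\gamma\cG$ with $\gamma\in\Gamma$. For nonempty $A$,
define
\[
\lambda(A)=\E_\gamma\sum_{G\in\gamma\cG,\ G\supseteq A}s^{|G\setminus A|},
\]
where $\gamma$ is uniform in $\Gamma$. This function is $\Gamma$-invariant and
vanishes on sets of size greater than $d$. Since each $G$ has at most $2^d$
subsets,
\begin{equation}\label{e:lambda}
\sum_{A\ne\varnothing}s^{|A|}\lambda(A)\le B,\qquad
\sum_{L\supseteq A}s^{|L\setminus A|}\lambda(L)\le2^d\lambda(A).
\end{equation}

\smallskip\noindent\emph{Step 2: choice of scale.}
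For $0<\tau<1$ let $w(\tau)=\lceil dB/(\tau\delta)\rceil$. By
Theorem~\ref{t:sketch} and \eqref{e:basic}, for each $i$ there is a function
$F_i=h_i\circ J_{\cH_i}$, with $h_i$ monotone and $\cH_i$ a $d^*$-bounded
family, such that
\begin{equation}\label{e:Fi}
\|\cH_i\|_s\le B^*,\qquad\mu_{p_i}(F_i\ne f)\le\delta\Lambda^{-w(\tau)}.
\end{equation}
Here $d^*=d^*(\tau)$ and $B^*=B^*(\tau)\ge1$ depend only on $\tau$ and
$k,\Lambda,K,\epsilon$. Define
\[
\tau_0=\frac\delta B,\qquad
\tau_{t+1}=\frac{\delta\,\tau_t}{2^{d+d^*(\tau_t)}B^*(\tau_t)}.
\]
By \eqref{e:lambda}, there is $t<\lceil B/\delta\rceil$ such that
$\tau=\tau_t$ and $\tau'=\tau_{t+1}$ satisfy
\begin{equation}\label{e:gap}
\sum_{A:\ \tau'\le\lambda(A)<\tau}s^{|A|}\lambda(A)\le\delta.
\end{equation}
Fix this $\tau$, together with the corresponding $w=w(\tau)$, $d^*$, $B^*$ and
$F_i$. Note that $w$ is bounded in terms of $k,\Lambda,K,\epsilon$. Call the
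sets appearing in \eqref{e:gap} \emph{intermediate}, and let
\[
\cT=\{L\ne\varnothing:\lambda(L)\ge\tau,
\text{ and no subset of $L$ is intermediate}\}.
\]
Write $J=J_{\cT}$. The family $\cT$ is $\Gamma$-invariant and $d$-bounded, and
$\|\cT\|_s\le B/\tau$. Therefore, at each density $p_j$,
\begin{equation}\label{e:small.sketch}
\P(|J(\bY)|>w)\le\delta.
\end{equation}

\smallskip\noindent\emph{Step 3: the invariant sketch has small MMSE.}
Work at density $p_j$, and let $\gamma,\gamma'$ be independent uniform
elements of $\Gamma$. Suppose that
$J_{\gamma\cG}(\bY)\cap J_{\gamma'\cG}(\bY)\not\subseteq J(\bY)$. Then $\bY$
contains sets $G\in\gamma\cG$ and $G'\in\gamma'\cG$ whose intersection $A$ is
nonempty and is not in $\cT$. So either $\lambda(A)<\tau$, or $G$ has an
intermediate subset. The first possibility has probability at most
\[
\sum_{A:\ \lambda(A)<\tau}s^{|A|}\lambda(A)^2\le\tau B\le\delta,
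\]
and the second has probability at most $\delta$ by \eqref{e:gap}. Outside
these events, a set $T\not\subseteq J(\bY)$ satisfies
$T\not\subseteq J_{\gamma\cG}(\bY)$ or $T\not\subseteq J_{\gamma'\cG}(\bY)$.
The sum in \eqref{e:mmse.fourier} never exceeds one, so
\begin{equation}\label{e:mmse.T}
\mmse_{p_j}(f,\cT)\le4\delta.
\end{equation}

\smallskip\noindent\emph{Step 4: a monotone exchange.}
Define
\[
\Psi_i(x,v)=h_i\Big(\bigcup\big\{H\in\cH_i:
J(H)\subseteq x,\ H\setminus J(H)\subseteq v\big\}\Big).
\]
This function is monotone in $x$. Also $\Psi_i(x,v)=\Psi_i(J(x),v)$, since
$J(H)$ is a union of members of $\cT$.

Fix $i\le j$, and consider the Bernoulli model at density $p_j$. Obtain $\bV'$
by keeping each element of $\bV$ independently with probability $p_i/p_j$.
Then $\bV'\sim\mu_{p_i}$, independently of $\bS$. Let
\[
\bZ=(\bS\cap J(\bY))\cup(\bV'\setminus J(\bY)),\qquad
\bS^*=(\bS\cap J(\bY))\cup(\bV\setminus J(\bY)).
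\]
We claim that, with probability at least $1-19\delta$,
\begin{equation}\label{e:chain}
\Psi_i(\bS,\bV')=F_i(\bZ)=f(\bZ)\le f(\bS^*)=f(\bS).
\end{equation}
The inequality always holds because $\bZ\subseteq\bS^*$, and it is an equality
if $i=j$. The last equality fails with probability at most $16\delta$, by
Lemma~\ref{l:swap} and \eqref{e:mmse.T}.

The first equality holds provided that $H\cap J(\bY)=J(H)$ for every
$H\in\cH_i$ contained in $\bY$, since the union defining $\Psi_i(\bS,\bV')$ is
then $J_{\cH_i}(\bZ)$. If this condition fails for $H$, then $\bY$ contains
some $L\in\cT$ for which $A=H\cap L$ is nonempty and is not in $\cT$. As $L$
has no intermediate subset, this forces $\lambda(A)<\tau'$. By
\eqref{e:lambda}, the probability of failure is at most
\[
\sum_{H\in\cH_i}s^{|H|}
\sum_{\substack{\varnothing\ne A\subseteq H\\ \lambda(A)<\tau'}}\
\sum_{L\in\cT,\ L\supseteq A}s^{|L\setminus A|}
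\le B^*\,2^{d^*}\,\frac{2^d\tau'}{\tau}=\delta.
\]

For the second equality, condition on $\bY$. Then $\bZ$ and $\bV'$ both have
product laws on the subsets of $\bY$. Their marginals agree outside $J(\bY)$.
An element of $J(\bY)$ is more likely to lie in $\bZ$ than in $\bV'$, by the
factor $p_j/p_i\le\Lambda$. So the conditional law of $\bZ$ has density at
most $\Lambda^{|J(\bY)|}$ with respect to that of $\bV'$. By \eqref{e:Fi} and
\eqref{e:small.sketch},
\[
\P(F_i(\bZ)\ne f(\bZ))\le\delta+\Lambda^w\mu_{p_i}(F_i\ne f)\le2\delta.
\]
This proves the claim \eqref{e:chain}.

\smallskip\noindent\emph{Step 5: averaging.}
Let $\Phi_i(x)=\E\,\Psi_i(\gamma x,\bV')$, where $\gamma$ is uniform in
$\Gamma$ and $\bV'\sim\mu_{p_i}$ is independent of $\gamma$. The function
$\Phi_i$ is monotone and $\Gamma$-invariant, and $\Phi_i=\Phi_i\circ J$. By
\eqref{e:chain} and the invariance of $f$,
\[
\E_{\mu_{p_i}}[f(1-\Phi_i)]\le19\delta,\qquad
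\E_{\mu_{p_j}}[(1-f)\Phi_i]\le19\delta\quad\text{for }i\le j.
\]
Let the terms of $D_i$ be the sets $T$ with $|T|\le w$ and $\Phi_i(T)\ge1/2$.
Then $D_i(x)\le\Ind{\Phi_i(x)\ge1/2}$, with equality whenever $|J(x)|\le w$.
Markov's inequality and \eqref{e:small.sketch} now give \eqref{e:compatible}.

Finally, suppose $k=\Lambda=1$. Then the accuracy required in \eqref{e:Fi}
does not depend on $\tau$, and we can take $d,d^*\le CK/\epsilon$ and
$B,B^*\le\exp(CK/\epsilon)$. There are at most $\exp(CK/\epsilon)$ scales, and
consecutive ones differ by a factor of at most $\exp(CK/\epsilon)$. This gives
$w\le\exp\exp(CK/\epsilon)$.
\end{proof}

\subsection{Hitting times are local}\label{ss:hitting}
We combine the DNFs $D_i$ using a clock, which reads off the density from a
small fixed set of coordinates.

\begin{proof}[Proof of Theorem~\ref{t:hitting}]
Throughout the proof, ``bounded'' means bounded in terms of $\epsilon$.

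\smallskip\noindent\emph{Step 1: a grid of densities.}
Define $p_c$ by $\mu_{p_c}(f)=1/2$. Let $m=\lceil4/\epsilon\rceil$,
$a=p_c/m$ and $b=\min(1,mp_c)$. Taking a union of $m$ independent samples, as
in \cite{BT87}, shows that $1-\mu_{mt}(f)\le(1-\mu_t(f))^m$ for $t\le1/m$.
Consequently,
\begin{equation}\label{e:window}
\P(a<\hit(f)\le b)\ge1-\frac1m-2^{-m}\ge1-\frac\epsilon2.
\end{equation}
Let $\kappa=(1+\epsilon)^{1/4}$ and $K=1/\log\kappa$. Since
$\int_0^1I_t(f)\,dt/t=1$, we can successively choose
$p_i\in[a\kappa^{2i-3},a\kappa^{2i-2}]$ with $I_{p_i}(f)\le K$. We stop at the
first $k$ with $p_k\ge\min(b,\kappa^{-4})$. Then
\[
p_1\le a,\qquad\kappa\le p_{i+1}/p_i\le\kappa^3,\qquad p_k\le1/\kappa,
\]
and both $k$ and $p_k/p_1$ are bounded.

\smallskip\noindent\emph{Step 2: approximations on the grid.}
We claim that there are monotone DNFs $D_1,\ldots,D_k$ of bounded width that
satisfy \eqref{e:compatible} with $\delta=\epsilon/(8k^2)$ in place of
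$\epsilon$. If $p_k\le1/2$, this is Proposition~\ref{p:compatible} for the
trivial group. Otherwise all the $p_j$ are bounded away from zero and one.
Friedgut's junta theorem \cite{Fri98}, applied at each $p_j$, then gives a set
$A$ of bounded size such that, under each $\mu_{p_j}$, the function $f$ is
within $\delta$ of some function of $x\cap A$. In this case put
\[
D_i(x)=\mathbf1\Big\{\E_{\bV\sim\mu_{p_i}}
f\big((x\cap A)\cup(\bV\setminus A)\big)\ge1/2\Big\}.
\]
Each $D_j$ is a monotone function of $x\cap A$. It is an optimal predictor of
$f$ from $x\cap A$ under $\mu_{p_j}$, so $\mu_{p_j}(D_j\ne f)\le\delta$. Since
$f$ is monotone, $D_i\le D_j$ for $i\le j$, and the claim follows.

\smallskip\noindent\emph{Step 3: a single DNF.}
We now find a monotone DNF $D$ of bounded width with
\begin{equation}\label{e:grid}
\P\big(D(x_{p_j})=f(x_{p_j})\text{ for all }j\le k\big)\ge1-\epsilon/2.
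\end{equation}
Let $M$ be a large constant depending on $\epsilon$. If $p_1n<M$, then
$\E|x_{p_k}|$ is bounded. In this case it suffices to take as terms all sets
$T$ with $f(T)=1$ and $|T|\le2p_kn/\epsilon$.

If $p_1n\ge M$, fix a set $R\subseteq[n]$ of size $\lceil M/p_1\rceil$, and
define
\[
Q_i(x)=\mathbf1\big\{|x\cap R|\ge\kappa^{-1/2}p_i|R|\big\},\qquad
D=\bigvee_{i=1}^k(Q_i\wedge D_i).
\]
Since $p_k|R|$ is bounded, $D$ is a monotone DNF of bounded width. Take $M$
large enough that, by Chebyshev's inequality, with probability at least
$1-\epsilon/4$ every $|x_{p_j}\cap R|$ is within a factor $\kappa^{1/3}$ of
its mean. On this event $Q_i(x_{p_j})=\Ind{i\le j}$, so that
$D(x_{p_j})=\max_{i\le j}D_i(x_{p_j})$. By Step~2, this maximum equals
$f(x_{p_j})$ for all $j$, except with probability at most
$2k^2\delta=\epsilon/4$. This proves \eqref{e:grid}.

With probability at least $1-\epsilon$, the events in \eqref{e:window} and
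\eqref{e:grid} both occur. The two hitting times then lie in a common interval
$(p_j,p_{j+1}]$, or else both lie in $(p_k,1]$. In the latter case $p_k<b$,
and so $p_k\ge\kappa^{-4}$. In either case they differ by a factor of at most
$\kappa^4=1+\epsilon$.
\end{proof}

\section{Conclusion}
We have shown that a monotone function of bounded total influence is close to
a monotone DNF of bounded width, and that the optimal width is
$\exp(\Theta(K/\epsilon))$. The planted model enters twice. The exchange of
signal and noise makes the approximation local, and sorting the posterior cube
makes it monotone.

We do not know the optimal bounds in the two extensions. For
Theorem~\ref{t:symmetric} there is a gap between the exponential lower bound
of Example~\ref{x:tribes} and our doubly exponential upper bound. For
Theorem~\ref{t:hitting} the gap is much wider, since the choice of scale in
\S\ref{ss:regular} gives a bound of tower type when $\Lambda>1$. The
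obstruction is that Lemma~\ref{l:sort}(b) needs signal and noise of equal
density, so one sorting operator does not serve a whole range of densities.
This leaves the following question:
\begin{quotation}\centering
\emph{Is every hitting time approximated, in the sense of
Theorem~\ref{t:hitting},\\ by that of a monotone DNF of width
$\exp(\mathrm{poly}(1/\epsilon))$?}
\end{quotation}

{\raggedright
}
\end{document}
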